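\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\z}{\boldsymbol{z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\inner}[2]{\left\langle{#1},{#2}\right\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\secff}{\mathit{I\!I}}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\begin{document}
\begin{center}
{\large\bf Flexible real analytic spheres\\ with and without cuspidal edges}
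\\[2mm]
Claude. Autonomous unpublished manuscript
\begin{quote}
{\small
We construct real analytic embedded spheres in Euclidean $3$-space
which admit non-trivial real analytic bendings.
Thus Euler's rigidity conjecture fails in the real analytic category.
The bendings slide the surface along itself, and they are not rigid
motions. We also construct closed real analytic fronts with only
cuspidal edges whose bendings change the limiting normal curvature
and the cuspidal curvature.}
\end{quote}
\end{center}

\section{Introduction}
Cuspidal edges are the simplest singularities of wave fronts in
$\R^3$. Their singular curvature $\kappa_s$ and limiting normal
curvature $\kappa_n$ were introduced in \cite{SUY}. Martins and Saji
\cite{MS} completed these to a list of invariants, including the
cuspidal curvature $\kappa_c$, which determine a cuspidal edge up to
order three. It is then natural to ask which of them can be changed by
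bending the surface. The quantities $\kappa_s$ and $|\kappa_n\kappa_c|$
cannot \cite{SUY,MSUY}. On the other hand, Naokawa, Umehara and Yamada
\cite{NUY} proved that a real analytic germ with $\kappa_n\ne0$ has
bendings which change $\kappa_n$ and $\kappa_c$. See \cite{HNUY} for
other singularities, and \cite{HNSUY} for neighborhoods of a closed
edge. These results come from the Cauchy--Kovalevskaya theorem, and
they do not apply to closed surfaces.

For closed surfaces, the existence of a bending is a classical problem
even when there are no singular points. Euler asserted that a closed
surface cannot be bent (see \cite[Problem 50]{Yau} and
\cite[Problem 1.2]{ARS}). This is true for convex surfaces, and it is
false for polyhedra \cite{Con}. Cohn-Vossen \cite{CV} found closed
surfaces of revolution with infinitesimal bendings. Isometric pairs of
real analytic tori are given in \cite{BHS}, and uncountably many
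mutually isometric smooth tight surfaces are given in \cite{GQRZ}, but
neither construction gives a continuous family. Recently Hu \cite{Hu}
announced a flexible $C^\infty$ sphere. As is pointed out in
\cite{ARS}, it contains open planar pieces and so is not real analytic.
To our knowledge, the real analytic case has remained open. In that
case no open piece of the surface can stay at rest during a non-trivial
bending, so that cutting and pasting is of no use.

In this paper we show (Theorem \ref{thm:main}) that
\begin{quote}
{\it there is a real analytic family of embeddings
$f_t:S^2\to\R^3$ with the same first fundamental form, which is not
obtained from $f_0$ by rigid motions.}
\end{quote}
These spheres can be taken arbitrarily close to a convex surface.
The same theorem gives a real analytic bending of a closed front whose
singular set consists of two circles of cuspidal edges, and this
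bending changes $\kappa_n$ and $\kappa_c$. Hence these invariants are
extrinsic even on closed real analytic fronts. The Gauss map of our
front is a diffeomorphism, as is that of an ovaloid.

Our bendings have the form
$$
f_t=f\circ\rho_t,
$$
where $\rho_t$ is the rotation of $S^2$ about an axis. The metric of
$f$ is rotationally symmetric, although $f$ is not a surface of
revolution. So the distances $|f_t(p)-f_t(q)|$ change with $t$, while
the image of $f_t$ does not. We do not know whether the image of a
closed real analytic immersion can change its shape in a bending. For
fronts with corank two points it can (Section \ref{sec:transl}).

We obtain $f$ by bifurcation from a surface of revolution with a belt
of negative curvature. The equation (Section \ref{sec:eq}) is fully
non-linear and of mixed type, and it has small divisors which depend on
the angle $\Theta$ swept by an asymptotic curve crossing the belt. The
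role of $\Theta$ was recently studied by Alencar, Rosenberg and Silva
Neto \cite{ARS}, who proved local rigidity for certain rational values
of $\Theta/\pi$ and found analytic spheres with infinitely many
infinitesimal bendings. We take a quadratic irrational $\Theta/\pi$ and
a cyclic symmetry of high order, so that the linearized operator has an
$L^2$-bounded inverse modulo its kernel (Section \ref{sec:lin}). In
Section \ref{sec:nonlin} we solve the equation together with a change
of coordinates which straightens the characteristics in the belt. The
solution depends holomorphically on its amplitudes, and by symmetry
this forces it to be real analytic.

Several of our tools come from other small divisor problems. Badly
approximable frequencies were used to obtain bounded inverses of the
wave operator in \cite{McK,BP}. Straightening the linearized operator
by a change of coordinates is a basic step in the theory of water
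waves, for example in \cite{IP}. The iteration in the appendix is the
Nash--Moser scheme with an approximate inverse, due to Zehnder
\cite{Zeh}.

\section{Preliminaries}
A smooth map $f$ from a surface into $\R^3$ is a {\em front\/} if it
has a unit normal field $\nu$ such that $(f,\nu)$ is an immersion. Its
singular points are the zeros of $\lambda=\det(f_u,f_v,\nu)$.

\begin{lemma}[\cite{KRSUY}]\label{lem:edge}
A singular point of rank one of a front is a cuspidal edge if and only
if $d\lambda$ does not vanish on the kernel of $df$.
\end{lemma}

If $\hat\gamma$ is the image of a curve of cuspidal edges, then
$\kappa_n=|\inner{\hat\gamma''}{\nu}|/|\hat\gamma'|^2$. About
$\kappa_c$ we only use that it is non-zero, and that
$|\kappa_n\kappa_c|$ is determined by the first fundamental form
\cite{MSUY}.

Two maps $f,f'$ are {\em congruent\/} if $f'=T\circ f$ for an isometry
$T$ of $\R^3$. A {\em bending\/} is a family $f_t$, continuous in the
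$C^2$ topology, of maps with the same first fundamental form. It is
{\em trivial\/} if every $f_t$ is congruent to $f_0$ (cf.\
\cite[Definition 1.1]{ARS}), and it is {\em real analytic\/} if
$(p,t)\mapsto f_t(p)$ is so.

We write points of the unit sphere as
$p=(\cos s\cos\theta,\cos s\sin\theta,\sin s)$. Let $G\subset SO(3)$ be
the group generated by the rotations $\rho_t(s,\theta)=(s,\theta+t)$
and the half-turn $\iota(s,\theta)=(-s,-\theta)$. A function of the
form $v(s)e^{im\theta}$ is said to be of {\em mode\/} $m$. The symbols
$\nabla$, $\dv$ and $dA$ refer to the round metric. We denote the
Sobolev $H^k$ norm by $\|\cdot\|_k$, the $L^2$ norm by $\|\cdot\|$, and
the $C^k$ norm by $|\cdot|_k$.

For functions $h,\psi$ on $S^2$ we set $Q_\psi=\nabla^2\psi+\psi I$ and
$$
P_h\psi=\tr(\cof Q_h\cdot Q_\psi)
=\dv(\cof Q_h\,\nabla\psi)+(\tr Q_h)\psi,
$$
where $\cof Q=(\tr Q)I-Q$. The second equality holds because $\cof Q_h$
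is divergence free. The two expressions show that
$\int\varphi\,P_h\psi\,dA$ is symmetric in $\varphi,h,\psi$.

If $h=h(s)$, then $Q_h$ has the eigenvalues $r_1=h+h''$ and
$r_2=h-h'\tan s$, and
\begin{equation}\label{eq:P}
P_h\psi=\frac{(r_2\cos s\,\psi_s)_s}{\cos s}+r_2b\,\psi_{\theta\theta}
+(r_1+r_2)\psi,\qquad b=\frac{r_1}{r_2\cos^2s}.
\end{equation}
We call a $G$-invariant real analytic function $h>0$ a {\em profile\/}
if $r_2>0$ on $S^2$ and there is $s_0\in(0,\pi/2)$ such that
$$
r_1<0\ \ (|s|<s_0),\qquad r_1>0\ \ (|s|>s_0),\qquad r_1'(s_0)\ne0 .
$$
The set $B=\{|s|\le s_0\}$ is called the {\em belt}, and we put
$$
\Theta(h)=\int_{-s_0}^{s_0}\sqrt{-b}\,ds .
$$

A profile defines two surfaces of revolution,
$$
f_h=hp+\nabla h\qquad\text{and}\qquad f_h^*=p/h .
$$
Since $df_h=Q_h$, the first is a front with unit normal $p$. By Lemma
\ref{lem:edge}, its singular set $\partial B$ consists of cuspidal
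edges. The second is an embedding with unit normal $\nu=f_h/|f_h|$. Its
support function and second fundamental form are
\begin{equation}\label{eq:dual}
\inner{f_h^*}{\nu}=\frac1{|f_h|},\qquad
\secff=\inner{df_h^*}{d\nu}=\frac{Q_h}{h|f_h|}.
\end{equation}

\section{Equations of isometric maps}\label{sec:eq}
In this section we describe maps isometric to $f_h^*$, and maps
isometric to $f_h$, by a scalar equation $F(h,\psi)=0$. Here $\psi$ is
a function with small $C^2$ norm. The first equation is that of Darboux
(see \cite{HH}). Its variational nature, and the duality between the
two linearized problems, are classical (see \cite{Iz}).

\subsection{Star-shaped surfaces}
Let $g$ be the metric of $f_h^*$ and $K$ its curvature. In this
subsection derivatives, cofactors and determinants are taken with
respect to $g$, except in $\cof Q_h$. We set
$$
\varrho=\frac1{2h^2}+\frac\psi h,\qquad
w=\sqrt{2\varrho-|\nabla\varrho|^2},\qquad S=g-\nabla^2\varrho,
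$$
\begin{equation}\label{eq:F1}
F(h,\psi)\,dA=\frac{Kw^2-\det S}{hw^3}\,dA_g .
\end{equation}
Put $r=\sqrt{2\varrho}$ and $\hat g=(g-dr^2)/r^2$, and let $\hat K$ be
the curvature of $\hat g$. In the cone over $(S^2,\hat g)$, the graph of
$r$ has the first fundamental form $g$ and the second fundamental form
$S/w$. Its Gauss equation is $K-\det S/w^2=(\hat K-1)w^2/r^4$. Hence
$F=0$ if and only if $\hat K=1$. In this case there is an isometry $N$
of $(S^2,\hat g)$ onto the unit sphere, and
\begin{equation}\label{eq:f1}
f=rN
\end{equation}
is a star-shaped embedding with the fundamental forms $g$ and $S/w$.

We have $w\nabla w=S\nabla\varrho$ and $\dv\cof S=K\nabla\varrho$.
Therefore
$$
\dv(w^{-3}\cof S)=(Kw^{-3}-3w^{-5}\det S)\nabla\varrho .
$$
Using $w\dot w=\dot\varrho-\inner{\nabla\varrho}{\nabla\dot\varrho}$,
we see that the linearization of $w^{-3}(Kw^2-\det S)$ is
$\dv(w^{-3}\cof S\,\nabla\dot\varrho)$ plus a term of order zero. Since
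$\dot\varrho=\dot\psi/h$, the operator $D_\psi F$ is symmetric with
respect to $dA$.

At $\psi=0$ we have $S=w^2Q_h/h$ by \eqref{eq:dual}, and
$dA_g=dA/(h^3w)$. So the principal coefficient of $D_\psi F(h,0)$ is
$\cof Q_h$, and $D_\psi F(h,0)-P_h$ has order zero. Both operators
annihilate the linear functions $\inner{p}{a}$, which correspond to
translations of $f^*_h$. Thus they are equal.

\subsection{Fronts}
Put $Y=\psi p+\nabla\psi$, so that $\inner{dY}{p}=0$. Let $\hat Y$ be
the matrix of $a\mapsto Y\times a$, and let $M_\pm=I\pm\hat Y$. We set
$$
R=M_-^{-1}M_+\in SO(3),\qquad
q=\frac{M_+^{-1}p}{|M_+^{-1}p|},\qquad
\sigma=M_-^{-1}d(f_h\circ q),
$$
\begin{equation}\label{eq:F2}
F(h,\psi)\,dA=\frac{\det(p,dY,\sigma)}{1+|Y|^2}.
\end{equation}
Here $q$ is a diffeomorphism of $S^2$, and products of $1$-forms are
wedge products. Since $M_+$ is the transpose of $M_-$, we have
$\inner{\sigma}{p}=0$. Hence
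$M_-d\sigma=dY\times\sigma=\det(p,dY,\sigma)\,p$. If $F=0$, then
$R\,d(f_h\circ q)=2\sigma-d(f_h\circ q)$ is closed, and we can define
$f:S^2\to\R^3$ by
\begin{equation}\label{eq:f2}
d(f\circ q)=R\,d(f_h\circ q).
\end{equation}
This map is isometric to $f_h$. Its unit normal is given by
$\nu\circ q=Rq$ and is a diffeomorphism. So $f$ is a front, and its
singular set $\partial B$ consists of cuspidal edges by Lemma
\ref{lem:edge}.

To see that $D_\psi F$ is symmetric, write $R^{-1}dR=\hat\omega$, where
$\omega=2M_-dY/(1+|Y|^2)$, and consider
$$
\mathcal H(\psi)=\int\langle\omega\wedge d(f_h\circ q)\rangle .
$$
This integral is invariant under changes of variables, so we may
compute its variation with $q$ kept fixed. The variation $\dot Y$ of
$Y$ at fixed $q$ differs from the one at fixed $p$ by a vector in the
image of $dY$. Hence $\langle\dot Y,p\rangle=\dot\psi$. With
$Z=2M_-\dot Y/(1+|Y|^2)$ we have $\dot\omega=dZ+\omega\times Z$. By the
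Stokes theorem and $\det M_-=1+|Y|^2$,
$$
\dot{\mathcal H}=-\int\det(Z,\omega,M_-\sigma)
=-4\int\dot\psi\,F(h,\psi)\,dA .
$$
Thus $D_\psi F$ is the Hessian of $-\mathcal H/4$, and it is symmetric.
At $\psi=0$ it equals $P_h$ by \eqref{eq:F2}.

We have proved the following proposition. Until Section
\ref{sec:main}, $F$ denotes either of \eqref{eq:F1} and \eqref{eq:F2}.

\begin{proposition}\label{prop:F}
Let $h$ vary in a finite dimensional affine family of profiles.
\begin{enumerate}
\item $F(h,\psi)(p)$ is a real analytic function of the parameters, of
$p$, and of the $2$-jet of $\psi$ at $p$. It commutes with the action
of $G$, and $F(h,0)=0$.
\item $D_\psi F(h,\psi)$ is symmetric for every small $\psi$, and
$D_\psi F(h,0)=P_h$.
\item A small real analytic solution of $F(h,\psi)=0$ gives a real
analytic map \eqref{eq:f1} or \eqref{eq:f2}, which has the same first
fundamental form as $f_h^*$ or $f_h$, respectively.
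\end{enumerate}
\end{proposition}

\section{The linearized operator}\label{sec:lin}
Let $h$ be a profile, $P=P_h$ and $a_0=\cof Q_h$. We fix
$s_1\in(s_0,\pi/2)$ and a smooth even function $\chi(s)$ which equals
$1$ for $|s|\le s_1$ and vanishes near the poles.

For a large constant $C_1$, the operator $P+C_1\partial_\theta^2$ is
elliptic on $S^2$. Hence on functions of mode $m$ the operator $P$ is
self-adjoint with discrete spectrum, and its eigenfunctions are real
analytic. The eigenvalues are simple, because $r_2\cos s$ times the
Wronskian of two eigenfunctions with the same eigenvalue is constant
and vanishes at the poles. In mode $0$ the kernel is spanned by
$\phi_0=\sin s$.

\subsection{Basic estimates}
\begin{lemma}\label{lem:weight}
Let $r_+=\max(r_1,0)$. For smooth $v$ it holds that
$$
\|r_+^2\nabla v\|+\|r_+^4\nabla^2v\|\le C(\|Pv\|+\|v\|).
$$
Consequently, if a smooth symmetric tensor $e$ vanishes on $B$, then
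\begin{equation}\label{eq:flat}
\|\dv(e\nabla v)\|\le C|e|_5(\|Pv\|+\|v\|).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $v$ is real. Put $Dv=\dv(a_0\nabla v)$ and
$M=\|Pv\|+\|v\|$, so that $\|Dv\|\le CM$. Outside $B$ we have
$a_0\ge cr_+I$ with $c>0$. For $l\ge3$, integration by parts gives
\begin{equation}\label{eq:parts}
c\int r_+^{l+1}|\nabla v|^2\le-\int r_+^l\,v\,Dv+\frac12\int v^2D(r_+^l).
\end{equation}
Taking $l=3$, we get $\|r_+^2\nabla v\|\le CM$. Let $X$ be a Killing
field of $S^2$. Then $D(Xv)=\dv Z$, where
$Z=(Dv)X-(\mathcal L_Xa_0)\nabla v$ satisfies $\|r_+^2Z\|\le CM$.
Applying \eqref{eq:parts} to $Xv$ with $l=7$, we obtain
\begin{align*}
\|r_+^4\nabla Xv\|^2
&\le C\int|Z|\bigl(r_+^7|\nabla Xv|+r_+^6|\nabla v|\bigr)
 +C\int r_+^5|\nabla v|^2\\
&\le CM\|r_+^4\nabla Xv\|+CM^2 .
\end{align*}
The first assertion follows, since Killing fields span each tangent
plane. The function $r_+$ is comparable to the distance from $B$. So
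$|e|+|\nabla e|\le C|e|_5r_+^4$ by Taylor's formula, which gives
\eqref{eq:flat}.
\end{proof}

\begin{lemma}\label{lem:gap}
Put $E=2\Theta/\pi$ and $\delta_m=|m|\dist(mE,\Z)$. There is a constant
$C_0$, independent of $m$, such that every smooth $v$ of mode $m$
satisfies
$$
\delta_m\|v\|\le C_0(\|Pv\|+\|v\|).
$$
The same $C_0$ can be used for all profiles in a
$C^\infty$-neighborhood of $h$.
\end{lemma}
\begin{proof}
We compare $P$ with the harmonic oscillator, as in \cite{Olv}. Define
$\zeta(s)$ by
$$
\int_0^\zeta\sqrt{|t^2-E|}\,dt=\int_0^s\sqrt{|b(t)|}\,dt .
$$
By the choice of $E$ we have $\zeta(\pm s_0)=\pm\sqrt E$. When the two
integrals are taken from these points, their signed $2/3$ powers are
smooth local coordinates. Hence $\zeta$ is smooth, $\zeta'>0$, and
$(\zeta^2-E)\zeta'^2=b$. By \eqref{eq:P}, on functions of mode $m$ we
can write
$$
P=c_1\bigl(\partial_\zeta^2-m^2(\zeta^2-E)+c_0\bigr)c_2
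\qquad(|s|<\pi/2),
$$
where $c_0,c_1,c_2$ are smooth, independent of $m$, and $c_1,c_2>0$.
For $m\ne0$, the spectrum of $\partial_\zeta^2-m^2(\zeta^2-E)$ on
$L^2(\R)$ consists of the numbers $m^2E-|m|(2l+1)$, $l=0,1,\dots$.
Their absolute values are at least $\delta_m$. Therefore
$\delta_m\|\chi v\|\le C(\|P(\chi v)\|+\|v\|)$. Since $r_+$ is positive
on the support of $1-\chi$, Lemma \ref{lem:weight} bounds both
$\|P(\chi v)\|$ and
$$
\delta_m\|(1-\chi)v\|\le\|(1-\chi)v_\theta\|
$$
by $C(\|Pv\|+\|v\|)$. All the constants are locally uniform in $h$.
\end{proof}

\subsection{Resonant profiles}
The substitution $s=s_0\sin\varphi$ shows that $\Theta$ depends
smoothly on $h$. If $\dot b$ is the variation of $b$ caused by a
variation $\dot h$, then
\begin{equation}\label{eq:dTheta}
d\Theta(\dot h)=-\frac12\int_{-s_0}^{s_0}\frac{\dot b}{\sqrt{-b}}\,ds .
\end{equation}
For $\dot h=1$ we have $\dot b=(r_2-r_1)/(r_2\cos s)^2>0$ on $B$. Hence
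$d\Theta(1)<0$.

\begin{lemma}\label{lem:trans}
Let $\phi\ne0$ be a solution of $P\phi=0$ of mode $m\ge2$. Then there
is a polynomial $h_1$ in $\sin^2s$ such that
$$
d\Theta(h_1)=0,\qquad \int\bar\phi\,P_{h_1}\phi\,dA\ne0 .
$$
\end{lemma}
\begin{proof}
Let $\phi_1,\phi_2$ be the real and imaginary parts of $\phi$. By the
symmetry of the trilinear form, the integral equals
$2\int h_1(\det Q_{\phi_1}+\det Q_{\phi_2})\,dA$. Outside $B$ the
tensor $a_0$ is positive definite and $\tr(a_0Q_{\phi_j})=0$. So
$\det Q_{\phi_j}\le0$ there, with equality only where $Q_{\phi_j}=0$.
If $Q_\phi$ vanished on a polar cap, then $\phi$ would be linear on it.
Since $m\ge2$, it would vanish there, and then everywhere by
\eqref{eq:P}. Thus some smooth $G$-invariant $h_1\ge0$ supported outside
$B$ has both properties. We approximate it in $C^2$ by a polynomial in
$\sin^2s$, and add a small constant to restore $d\Theta(h_1)=0$.
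\end{proof}

Let $C^\infty_n$ be the space of smooth complex functions on $S^2$
which are invariant under $\rho_{2\pi/n}$. We say that a profile $h$ is
{\em resonant of order\/} $n\ge2$ if the following hold.
\begin{enumerate}
\item $\Theta/\pi$ is a quadratic irrational.
\item The kernel $\N$ of $P$ on $C_n^\infty$ is spanned by $\phi_0$ and
two non-zero functions $\phi_\pm=y(s)\cos s\,e^{\pm in\theta}$, where
$y$ is real.
\item If $\Pi$ is the orthogonal projection onto $\N$, then
$\|v\|\le C\|(P+\Pi)v\|$ for all $v\in C^\infty_n$.
\end{enumerate}
Since the eigenvalues are simple, $y$ is even or odd.

\begin{proposition}\label{prop:res}
Every profile is a $C^\infty$-limit of resonant profiles.
\end{proposition}
\begin{proof}
We work in a small neighborhood of $h$ on which $C_0$ is fixed. On
functions of mode $m$, the quadratic form of $-P$ is proportional to
$$
\int\bigl(r_2|v'|^2+(m^2r_2b-r_1-r_2)|v|^2\bigr)\cos s\,ds .
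$$
By Weyl's law, that is, by Dirichlet--Neumann bracketing, it has
$m\Theta/\pi+o(m)$ negative eigenvalues as $m\to\infty$. Fix a small
$t_0>0$. Since $\Theta(h+t_0)<\Theta(h)$, these numbers are different
for $h$ and $h+t_0$ when $m$ is large. Hence there are an integer
$n_0\ge\max(2,6C_0)$ and $t\in[0,t_0]$ such that $P_{h+t}$ has the
eigenvalue $0$ in mode $n_0$. We rewrite $h+t$ as $h$.

Take $h_1$ by Lemma \ref{lem:trans} for the corresponding eigenfunction
$\phi$, and consider the family $h+\mu_1h_1+\mu_2$. The eigenvalue
extends to a smooth function $\Lambda(\mu)$, whose derivative in
$\mu_1$ is $\int\bar\phi P_{h_1}\phi\,dA/\|\phi\|^2\ne0$. So
$(\Lambda,\Theta)$ is a coordinate system near $\mu=0$. The numbers
whose continued fractions end in $1,1,1,\dots$ are dense. We can
therefore choose $\mu$ arbitrarily small so that $\Lambda=0$ and $n_0E$
is such a number. It is a quadratic irrational, and
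$$
\liminf_{j\to\infty}\,j\dist(jn_0E,\Z)=1/\sqrt5 .
$$
Hence $\delta_{jn_0}\ge n_0/3\ge2C_0$ for large $|j|$. By Lemma
\ref{lem:gap}, $\|v\|\le\|Pv\|$ holds in all these modes.

In particular, $P$ has a kernel in only finitely many of the modes
$jn_0$. Let $n\ge n_0$ be the largest of them. Then (a) and (b) hold.
The operator $P+\Pi$ is invertible in each mode divisible by $n$, and
the inverse has norm at most $1$ in all but finitely many of them. This
proves (c).
\end{proof}

From now on $h$ is resonant of order $n$. All functions and tensors may
be complex, and they are invariant under $\rho_{2\pi/n}$.

\subsection{Perturbations of the operator}
\begin{proposition}\label{prop:inv}
Let $Lv=\dv(e\nabla v)+cv$, where $e$ and $c$ are smooth and $e$
vanishes on $B$. Put $|L|_k=|e|_k+|c|_k$. If $|L|_5$ is small, then
$T=P+\Pi+L$ is bijective on $C_n^\infty$, and for all $k\ge0$,
$$
\|T^{-1}g\|_k\le C_k\bigl(\|g\|_k+|L|_{k+5}\|g\|\bigr).
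$$
\end{proposition}
\begin{proof}
The inverse $\Gamma$ of $P+\Pi$, defined mode by mode, is bounded on
$L^2$. By \eqref{eq:flat}, $L\Gamma$ is bounded on $L^2$ with norm at
most $C|L|_5\le1/2$. So $T$ is injective, and $v=\Gamma u$ with
$u=(1+L\Gamma)^{-1}g$ solves $Tv=g$.

Rotations commute with $\Gamma$, and all $\theta$-derivatives of $e$
vanish on $B$. Hence the conjugate of $L\Gamma$ by $\rho_t$ is smooth
in $t$ in the operator norm. It follows that all $\theta$-derivatives
of $u$ belong to $L^2$, and that
$$
\|\partial_\theta^ku\|\le2\|\partial_\theta^kg\|
+C_k\sum_{j=1}^k|L|_{5+j}\|\partial_\theta^{k-j}u\|.
$$
By interpolation, the $j$-th term of the sum is at most a constant
times $\|\partial_\theta^ku\|^{1-j/k}(|L|_{k+5}\|u\|)^{j/k}$. Young's
inequality then gives
\begin{equation}\label{eq:theta}
\|\partial_\theta^kv\|\le C\|\partial_\theta^ku\|
\le C_k\bigl(\|g\|_k+|L|_{k+5}\|g\|\bigr).
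\end{equation}
The operators $T$ and $\partial_\theta$ have no common real
characteristic covector, so $v$ is smooth. For $k\ge2$, the usual
estimate for the elliptic operator $P+L+C_1\partial_\theta^2$ gives
$$
\|v\|_k\le C_k\bigl(\|g\|_{k-2}+\|v_{\theta\theta}\|_{k-2}
+(1+|L|_k)\|v\|\bigr).
$$
Expanding in spherical harmonics, we see that
$\|v_{\theta\theta}\|_{k-2}\le\ep\|v\|_k+C_\ep\|\partial_\theta^kv\|$
for every $\ep>0$. Together with \eqref{eq:theta}, this proves the
assertion for $k\ge2$. The case $k=0$ is clear. For $k=1$ we use the
energy inequality $\|v\|_1\le C(\|g\|+\|v_\theta\|+\|v\|)$ and
\eqref{eq:theta}.
\end{proof}

\subsection{Straightening of the characteristics}
Up to a factor, the principal coefficient of $P$ in the coordinates
$(s,\theta)$ is the diagonal matrix with entries $1$ and $b$. If a
contravariant tensor $a$ of this form is pulled back by the flow of
$\eta=\eta_1\partial_s+\eta_2\partial_\theta$, then the pair
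$(a^{s\theta}/a^{ss},a^{\theta\theta}/a^{ss})$ changes at the rate
$$
\K\eta=\bigl(-\partial_s\eta_2-b\,\partial_\theta\eta_1,\ \
2b\,\partial_s\eta_1+b'\eta_1-2b\,\partial_\theta\eta_2\bigr).
$$
For a pair $\gamma=(\gamma_1,\gamma_2)$ of functions on $B$, let
$\ell(\gamma)$ be the mean value of $\gamma_2$ with respect to
$ds\,d\theta/\sqrt{-b}$. By \eqref{eq:dTheta}, $\ell(0,\dot b)$ is a
fixed non-zero multiple of $d\Theta(\dot h)$.

\begin{proposition}\label{prop:char}
There is a linear map $\J$ from smooth pairs $\gamma$ on $B$ to smooth
vector fields on $B$, commuting with $G$ and with complex conjugation,
such that
$$
\K\J\gamma=\gamma-(0,\ell(\gamma)),\qquad
|\J\gamma|_k\le C_k|\gamma|_{k+4}.
$$
\end{proposition}
\begin{proof}
We may assume that $\ell(\gamma)=0$. We double $B$ to a torus by
$s=s_0\sin\varphi$. Then $-b=w^2$, where $w=w_0(s)\cos\varphi$ and
$w_0$ is smooth and positive. The equation $\K\eta=\gamma$ reads
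\begin{equation}\label{eq:K}
\partial_s\eta_2=w^2\partial_\theta\eta_1-\gamma_1,\qquad
\partial_s(w\eta_1)=w\,\partial_\theta\eta_2-\frac{\gamma_2}{2w}.
\end{equation}
For $W=\eta_2+w\eta_1$ this becomes the single equation
$$
W_\varphi-s_0w_0\cos^2\varphi\;W_\theta
=-s_0\Bigl(\gamma_1\cos\varphi+\frac{\gamma_2}{2w_0}\Bigr)
$$
on the torus. The right-hand side has mean zero. We solve the equation
in each mode $m$ as a periodic ordinary differential equation in
$\varphi$, and take the solution with mean zero. For $m\ne0$ this
requires a division by $e^{2im\Theta}-1$, whose absolute value is at
least $c/|m|$ because $\Theta/\pi$ is a quadratic irrational. Thus
$$
|\partial_\theta^lW|_0+|\partial_\varphi\partial_\theta^lW|_0
\le C_l|\gamma|_{l+4}.
$$
Let $\eta_2$ and $w\eta_1$ be the even and odd parts of $W$ with
respect to $\varphi\mapsto\pi-\varphi$. They satisfy \eqref{eq:K} in
the interior of $B$, and
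$|\partial_\theta^l\eta|_0\le C_l|\gamma|_{l+4}$.

It remains to estimate the $s$-derivatives. On the half $s\le0$ of $B$,
put $t=s+s_0$ and write $w=\sqrt t\,w_1$ with $w_1$ smooth and
positive. By \eqref{eq:K},
$$
w_1\eta_1=I_{1/2}(w_1\partial_\theta\eta_2)
-I_{-1/2}\Bigl(\frac{\gamma_2}{2w_1}\Bigr),\qquad
I_ag(t)=\frac1{\sqrt t}\int_0^t\tau^ag(\tau)\,d\tau .
$$
The formulas
$$
I_{-1/2}g=\int_0^1\tau^{-1/2}g(t\tau)\,d\tau,\qquad
(I_{1/2}g)'=g-\frac12\int_0^1\tau^{1/2}g(t\tau)\,d\tau
$$
show that $I_{-1/2}$ is bounded on $C^k$, and that $I_{1/2}$ is bounded
from $C^k$ to $C^{k+1}$. The other half of $B$ is treated in the same
way. Let $|\eta|_{k,l}$ be the maximum of
$|\partial_s^i\partial_\theta^j\eta|_0$ for $i\le k$, $j\le l$. Using
also the first equation of \eqref{eq:K}, we get
$$
|\eta|_{k+1,l}\le C_{k,l}(|\eta|_{k,l+1}+|\gamma|_{k+l+1}).
$$
By induction, $|\eta|_{k,l}\le C_{k,l}|\gamma|_{k+l+4}$. The map
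$\gamma\mapsto\eta$ commutes with conjugation, and we obtain $\J$ by
averaging it over $G$.
\end{proof}

\section{Solutions of the non-linear equation}\label{sec:nonlin}
Take $h_1$ by Lemma \ref{lem:trans} for $\phi_+$, and set
$h_\mu=h+\mu_1h_1+\mu_2$. In this section we prove the following.

\begin{theorem}\label{thm:bif}
Let $h$ be a resonant profile and $k\ge4$. For all small real $\ep$
there are $\mu=O(\ep^2)$ in $\R^2$ and a real analytic function
$\psi:S^2\to\R$ such that
$$
F(h_\mu,\psi)=0,\qquad
\psi=\ep(\phi_++\phi_-)+O(\ep^2)\quad\text{in }C^k .
$$
\end{theorem}

\subsection{The extended system}
We use the parameters $\z=(z_+,z_-,\mu_1)\in\C^3$ and the unknowns
$$
U=(u,\xi,\mu_2,\alpha)\in
C_n^\infty\times(C_n^\infty)^2\times\C\times\N .
$$
Suppose first that $U$ and $\mu_1$ are real and small. Then
$x=(s+\chi\xi_1,\theta+\chi\xi_2)$ is a diffeomorphism of $S^2$. We put
$\psi=u\circ x^{-1}$ and define a function $\E_1$ by
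$$
\E_1\,dA=x^*\bigl((F(h_\mu,\psi)-\alpha)\,dA\bigr).
$$
By the chain rule, $\E_1(p)$ is a function of $p$, $\mu$, $\alpha$ and
the $2$-jet of $(u,\xi)$ at $p$. Since $F$ and the elements of $\N$ are
real analytic, this function extends holomorphically in all variables
except $p$, and it is smooth in $p$. We use this extension to define
$\E_1$ for small complex data. The identities below are relations
between jets. We prove them for real data, and they hold for complex
data by analytic continuation.

By Proposition \ref{prop:F} (b), the operator $D_u\E_1$ is symmetric.
So
$$
D_u\E_1\,v=\dv(a\nabla v)+cv,
$$
where the symmetric tensor $a$ and the function $c$ depend on $\mu$ and
on the $2$-jet of $(u,\xi)$. We set
$$
\E_2=\Bigl(\frac{a^{s\theta}}{a^{ss}},\
\frac{a^{\theta\theta}}{a^{ss}}-b\Bigr)\Big|_B,\qquad
\E_3=\Pi u-z_+\phi_+-z_-\phi_-,
$$
and $\E=(\E_1,\E_2,\E_3)$. Here $B$ and $b$ belong to the fixed profile
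$h$. We have $\E=0$ at $U=0$, $\z=0$.

Let $\eta$ be a vector field supported in $|s|<s_1$. Composing both $u$
and $x$ with its flow does not change $\psi$, and it pulls back
$\E_1dA$ and $a\,dA$. Hence the variation
$(\dot u,\dot\xi)=(\eta u,\eta x)$ gives
\begin{equation}\label{eq:cov}
\dot\E_1=\dv(\E_1\eta),\qquad
|\dot\E_2-\K\eta|_0\le C|\E_2|_1|\eta|_1 .
\end{equation}

\subsection{An approximate inverse}
Let $\Ext$ be Seeley's extension operator \cite{See} in the variable
$s$, followed by a cut-off. It extends functions on $B$ to functions
supported in $|s|<s_1$, and it is bounded in all $C^k$ and $H^k$ norms.
We take it real and commuting with $G$, and apply it to components in
the coordinates $(s,\theta)$. Define a tensor $\tilde a$ and a function
$\varkappa$ close to $1$ by
$$
\tilde a^{ss}=a^{ss},\qquad
(\tilde a^{s\theta},\tilde a^{\theta\theta})
=(a^{s\theta},a^{\theta\theta})-a^{ss}\Ext\E_2,\qquad
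\varkappa^2=1+\chi\Bigl(\frac{a^{ss}}{r_2}-1\Bigr).
$$
Then $e=\tilde a/\varkappa^2-a_0$ vanishes on $B$. A direct calculation
gives
\begin{equation}\label{eq:conj}
\dv\bigl(\tilde a\nabla(v/\varkappa)\bigr)+cv/\varkappa
=\varkappa\,(P+L)v,\qquad Lv=\dv(e\nabla v)+\tilde cv,
\end{equation}
where
$\tilde c=c/\varkappa^2-\tr Q_h-\dv((a_0+e)\nabla\varkappa)/\varkappa$.
This is where the symmetry of $D_\psi F$ is needed: it ensures that $L$
has order zero on $B$. Since $L=0$ at $U=0$, $\z=0$, Proposition
\ref{prop:inv} applies to $L$.

Given $g=(g_1,g_2,g_3)$, we look for an approximate solution of
$D\E(U)V=g$ in the form
$$
V=(v/\varkappa+\eta u,\ \eta x,\ \dot\mu_2,\ \dot\alpha).
$$
We require that
\begin{equation}\label{eq:sys}
\begin{aligned}
\varkappa(P+L)v+\dot\mu_2\,\partial_{\mu_2}\E_1
 +D_\alpha\E_1\,\dot\alpha&=g_1,\\
\K\eta+D_u\E_2\,(v/\varkappa)+\dot\mu_2\,\partial_{\mu_2}\E_2&=g_2,\\
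\Pi(v/\varkappa+\eta u)&=g_3 .
\end{aligned}
\end{equation}
By \eqref{eq:cov} and \eqref{eq:conj}, the first component of
$D\E(U)V-g$ is then
$\dv(\E_1\eta)+\dv((a-\tilde a)\nabla(v/\varkappa))$, and
\begin{equation}\label{eq:rem}
\|D\E(U)V-g\|\le C|\E|_1(|\eta|_1+|v|_2).
\end{equation}

To solve \eqref{eq:sys}, take
$(\beta,\dot\alpha,\dot\mu_2)\in\N\times\N\times\C$ and set
\begin{align*}
v&=(P+\Pi+L)^{-1}\bigl(\beta+(g_1-\dot\mu_2\,\partial_{\mu_2}\E_1
-D_\alpha\E_1\,\dot\alpha)/\varkappa\bigr),\\
\gamma&=g_2-D_u\E_2\,(v/\varkappa)-\dot\mu_2\,\partial_{\mu_2}\E_2,
\qquad \eta=\Ext\J\gamma .
\end{align*}
Then \eqref{eq:sys} holds if
\begin{equation}\label{eq:finite}
\Pi v=\beta,\qquad \Pi(v/\varkappa+\eta u)=g_3,\qquad \ell(\gamma)=0 .
\end{equation}
This is a system of seven linear equations in seven unknowns. Consider
it for $U=0$, $\z=0$ and $g=0$. Then $\partial_{\mu_2}\E_1=0$ and
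$D_\alpha\E_1\dot\alpha=-\dot\alpha$, so that $v=\beta+\dot\alpha$. The
first two equations give $\dot\alpha=\beta=0$. The third gives
$\dot\mu_2=0$, because
$\partial_{\mu_2}\E_2=(0,\partial_{\mu_2}b)$ and $d\Theta(1)\ne0$.
Hence \eqref{eq:finite} is uniquely solvable whenever $\z$ is small and
$U$ is small in a fixed Sobolev norm. We write the resulting $V$ as
$\mathcal R(U)g$.

\begin{proposition}\label{prop:hol}
For every $k\ge4$ there is a holomorphic map $\z\mapsto U(\z)$, defined
near $0\in\C^3$ and with $(u,\xi)$ of class $C^k$, such that $\E=0$ and
$U(0)=0$. It commutes with $G$ and with complex conjugation. If
$z_+=z_-=0$, then $u=0$ and $\alpha=0$.
\end{proposition}

Here $G$ and conjugation act on $(z_+,z_-)$ through the function
$z_+\phi_++z_-\phi_-$, and $\iota$ acts on $\xi$ by
$\xi\mapsto-\xi\circ\iota$.

\begin{proof}
We check the assumptions of Lemma \ref{lem:NM} for a large $d$. Apart
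from the linear component $\E_3$, the map $\E$ is a non-linear
differential operator of order two. So (a) and (b) follow from Moser's
inequalities and Taylor's formula.

The operator $\mathcal R(U)$ is composed of finitely many products,
smooth functions of jets, extensions, the operators in Propositions
\ref{prop:inv} and \ref{prop:char}, and the inverse of a matrix. Each
of them is tame, that is, it loses a fixed number of derivatives and
its bound is linear in the highest norms. This property is preserved by
composition. So $v$, $\eta$ and $V$ satisfy the first inequality in
(c). The second follows from \eqref{eq:rem} after increasing $d$. We
also take $d$ so large that $H^{2d}\subset C^k$.

All these operations preserve holomorphic dependence on $\z$. For
$(P+\Pi+L)^{-1}$ this follows from the Neumann series and the bounds of
Proposition \ref{prop:inv}. They also commute with $G$ and with
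conjugation, and so do the smoothing operators. Hence each iterate is
holomorphic and equivariant, and so is the uniform limit. For $\z=0$
all iterates vanish.

Finally, suppose that $z_\pm=0$, $u=0$ and $\alpha=0$. Then $\E_1$,
$\E_3$ and $\partial_{\mu_2}\E_1$ vanish. Thus for $g=-\E$ the solution
of \eqref{eq:finite} has $\beta=\dot\alpha=0$ and $v=0$, with
$\dot\mu_2$ determined by $\ell(\gamma)=0$. So $u$ and $\alpha$ remain
zero throughout the iteration.
\end{proof}

\subsection{The bifurcation equation}
We next choose $\mu_1$ so that $\alpha=0$. Write
$\alpha(\z)=\alpha_0\phi_0+\alpha_+\phi_++\alpha_-\phi_-$. Rotations
multiply $z_\pm$ and $\alpha_\pm$ by $e^{\pm int}$. Hence $\alpha_0$
and $\alpha_\pm/z_\pm$ are holomorphic functions of $(z_+z_-,\mu_1)$.
The half-turn changes the sign of $\phi_0$, and it interchanges
$\phi_+$ and $\phi_-$ up to a common sign. Therefore
$$
\alpha_0=0,\qquad \alpha_\pm=z_\pm A(z_+z_-,\mu_1)
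$$
for one holomorphic function $A$. If $z_+=z_-$ and $\mu_1$ are real,
then $U$ is real. In particular $A$ has real Taylor coefficients.

Let $z_\pm=0$ and let $\mu_1$ be real. We differentiate $\E_2=0$ with
respect to $\mu_1$ at $\mu_1=0$, and apply $\ell$. By \eqref{eq:K} we
have $\ell\circ\K=0$, and so
$d\Theta(h_1)+(d\mu_2/d\mu_1)\,d\Theta(1)=0$. Thus
$\mu_2=O(\mu_1^2)$. Next we differentiate $\E_1=0$ and $\E_3=0$ with
respect to $z_+$ at $z_\pm=0$. Since $\E_1$ vanishes whenever $u=0$ and
$\alpha=0$, we get
$$
P_{h_\mu}\psi_1=A(0,\mu_1)\phi_+,\qquad \Pi u_1=\phi_+,
$$
where $u_1=\partial u/\partial z_+$ and $\psi_1=u_1\circ x^{-1}$.
Multiplying by $\phi_-$ and integrating, we obtain
$$
A(0,\mu_1)\|\phi_+\|^2
=\int\psi_1\,(\mu_1P_{h_1}+\mu_2P_1)\phi_-\,dA .
$$
Hence $A(0,0)=0$, and so $\psi_1=u_1=\phi_+$ at $\mu_1=0$. It follows
that
$$
\frac{\partial A}{\partial\mu_1}(0,0)\,\|\phi_+\|^2
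=\int\phi_+P_{h_1}\phi_-\,dA\ne0 .
$$

By the implicit function theorem, $A(\ep^2,\mu_1)=0$ has a real
solution $\mu_1=O(\ep^2)$. For $\z=(\ep,\ep,\mu_1)$ we have $\alpha=0$
and $\xi=O(\ep)$. We also have $\mu_2=O(\ep^2)$, since $\mu_2$ is a
function of $(z_+z_-,\mu_1)$. So $\psi=u\circ x^{-1}$ is a real $C^k$
solution of $F(h_\mu,\psi)=0$ with the expansion stated in Theorem
\ref{thm:bif}.

\subsection{Real analyticity}
Near the poles the equation $F(h_\mu,\psi)=0$ is elliptic and real
analytic. A $C^4$ solution of such an equation is real analytic
\cite{Mor}. So it remains to consider the other points.

By equivariance, the pair $(u,\xi)\circ\rho_t$ is the one given by
Proposition \ref{prop:hol} for $\z=(\ep e^{int},\ep e^{-int},\m_1)$.
The latter is holomorphic in $t$ on a strip around $\R$, with values in
$C^4$. Hence $u$, $\xi$ and their derivatives up to order four are
holomorphic in $\theta$ on this strip, and continuous in $(s,\theta)$.

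Fix $(s_*,\theta_*)$ with $|s_*|<\pi/2$. The curve $x(s_*,\cdot)$ is
real analytic, and so is the $2$-jet of $\psi$ along it. The curve is
non-characteristic, since $a^{ss}$ is close to $r_2>0$. By the
Cauchy--Kovalevskaya theorem, near $x(s_*,\theta_*)$ there is a real
analytic solution $\tilde\psi$ which has the same $2$-jet as $\psi$
along the curve. Both $u$ and $\tilde\psi\circ x$ solve $\E_1=0$ with
the same $\xi$. Hence their difference $w$ satisfies
$$
w_{ss}=c_1w_{s\theta}+c_2w_{\theta\theta}+c_3w_s+c_4w_\theta+c_5w,
\qquad w=w_s=0\ \text{ on }s=s_* .
$$
Here the coefficients, the function $w$, and its derivatives up to
order two are continuous for $s$ near $s_*$ and holomorphic in $\theta$
on a fixed disc around $\theta_*$. In this class the Cauchy problem has
locally only one solution. This is the uniqueness part of the abstract
Cauchy--Kovalevskaya theorem \cite{Nir}, applied to the linear first
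order system for $(w,w_s,w_\theta)$. Thus $w=0$ near
$(s_*,\theta_*)$, and $\psi=\tilde\psi$ near $x(s_*,\theta_*)$. This
completes the proof of Theorem \ref{thm:bif}. \qed

\section{Real analytic bendings}\label{sec:main}
The metrics of $f_h^*$ and $f_h$ are rotationally symmetric, but the
solutions found in Theorem \ref{thm:bif} are not. This gives our main
result.

\begin{theorem}\label{thm:main}
Let $h$ be a profile and $k$ a positive integer. Every
$C^k$-neighborhood of $f_h^*$, and every $C^k$-neighborhood of $f_h$,
contains a real analytic map $f:S^2\to\R^3$ such that
$f_t=f\circ\rho_t$ is a non-trivial real analytic bending. More
precisely, for some integer $n\ge2$, the map $f_t$ is not congruent to
$f$ unless $t\in(2\pi/n)\Z$. Moreover, the following hold.
\begin{enumerate}
\item In the case of $f_h^*$, the map $f$ is an embedding.
\item In the case of $f_h$, the map $f$ is a front whose Gauss map is a
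diffeomorphism. Its singular set consists of two circles of cuspidal
edges with $\kappa_n\ne0$. At each singular point, $\kappa_n$ and
$\kappa_c$ of $f_t$ are non-constant functions of $t$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:res}, we may assume that $h$ is resonant of
some order $n$. We apply Theorem \ref{thm:bif} with $k+4$ in place of
$k$, and define $f$ by \eqref{eq:f1} or \eqref{eq:f2} for $h_\mu$ and
$\psi$. It is real analytic, and its first fundamental form is
invariant under $\rho_t$. So $f_t$ is a real analytic bending. After a
rigid motion, $f$ converges to $f_h^*$ or $f_h$ in $C^k$ as $\ep\to0$.
In the first case this holds because both fundamental forms converge,
and in the second case it is clear from \eqref{eq:f2}. We saw in
Section \ref{sec:eq} that $f$ is an embedding or a front of the stated
kind. It remains to prove non-triviality for small $\ep\ne0$.

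In the first case, let $\secff_0$ be the second fundamental form of
$f^*_h$. That of $f$ is $S/w=\secff_0+\ep\secff_1+O(\ep^2)$. With $w$
and the derivatives taken for $f_h^*$, we have
$$
w\secff_1=-\nabla^2\dot\varrho-\frac{\dot\varrho
-\inner{\nabla\varrho}{\nabla\dot\varrho}}{w}\,\secff_0,
\qquad \dot\varrho=\frac{\phi_++\phi_-}h .
$$
If $\secff_1$ vanished identically, then the $1$-jet of $\dot\varrho$
would satisfy a linear ordinary differential equation along every
curve. This jet vanishes at the poles since $n\ge2$. So we would have
$\dot\varrho=0$, which is false. Therefore the mode $n$ part of the
second fundamental form of $f$ is non-zero. If $f_t$ is congruent to
$f$, then $\rho_t$ preserves this form up to sign. The sign is
positive, because the form is definite at the poles. Hence $e^{int}=1$.

In the second case, we have $R\circ q^{-1}=I+2\hat Y+O(\ep^2)$ in
$C^1$, and $dY=Q_\psi$. Along $s=\pm s_0(h_\mu)$, it follows from
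\eqref{eq:f2} that
\begin{equation}\label{eq:kn}
\kappa_n=\frac{|\inner{\nu_\theta}{f_\theta}|}{|f_\theta|^2}
=\frac{\inner{p_\theta+2Y_\theta\times p}{p_\theta}}{r_2\cos^2s}+O(\ep^2)
=\frac{1+4n\ep\,y'(s)\sin n\theta}{r_2}+O(\ep^2).
\end{equation}
Here we used $p_s\times p=p_\theta/\cos s$ up to the orientation of
$(s,\theta)$, which only affects the sign of the term in $\ep$, and the
fact that the off-diagonal entry of $Q_\psi$ in the orthonormal frame
is $(\psi_\theta/\cos s)_s$. We may replace $\ep$ by $-\ep$ to fix this
sign.

We claim that $y'(\pm s_0)\ne0$. The equation $P\phi_+=0$ reads
$$
r_2\,(y''\cos s-2y'\sin s)
=r_1\Bigl(\frac{n^2-1}{\cos s}\,y+y'\sin s\Bigr).
$$
On $[s_0,\pi/2)$ it has the form $y''=c_1y'+c_0y$ with $c_0,c_1\ge0$.
If $y'(s_0)=0$, then $y(s_0)\ne0$, and $|y|$ is non-decreasing on this
interval. But $y$ tends to $0$ at the pole, because $\phi_+$ vanishes
there to order $n\ge2$. This proves the claim at $s_0$, and the claim
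at $-s_0$ follows by parity.

By \eqref{eq:kn}, the mode $n$ part of $\kappa_n$ is non-zero on each
singular circle. So $f_t$ can be congruent to $f$ only if $e^{int}=1$,
and $\kappa_n$ of $f_t$ at a fixed singular point varies with $t$.
Since $|\kappa_n\kappa_c|$ is non-zero and independent of $t$, the same
is true of $\kappa_c$.
\end{proof}

We remark that the embedded spheres in (a) are not surfaces of
revolution. Indeed, a metric of non-constant curvature has at most one
Killing field up to scale, and $\partial_\theta$ does not preserve the
second fundamental form.

\subsection{Example: Spheres close to a convex surface}
Let $h=1+c\cos2s$. Then
$$
r_1=1-3c\cos2s,\qquad r_2=1+c(1+2\sin^2s).
$$
So $h$ is a profile for $1/3<c<1$, and $f_h^*$ has the shape of a
peanut. For $c=1/3$, the surface $f^*_h$ is convex, and its curvature
vanishes only on the equator. By Theorem \ref{thm:main}, this convex
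surface is a $C^\infty$-limit of real analytic embedded spheres with
non-trivial real analytic bendings.

\subsection{Example: Translation fronts}\label{sec:transl}
If corank two points are allowed, then a closed real analytic front can
also change its shape. We apply the classical bending of translation
surfaces, due to Peterson and Bianchi, to closed curves with cusps. For
$1\le t<2$, define $\alpha(u),\beta(v)\in(-\pi/2,\pi/2)$ by
$\sin\alpha=(t/2)\sin u$ and $\sin\beta=(1/2t)\sin v$, and define $f_t$
by
$$
df_t=\sin3u\,(\cos\alpha,0,\sin\alpha)\,du
+\sin3v\,(0,\cos\beta,\sin\beta)\,dv .
$$
The function $\sin3u\cos\alpha$ changes sign under $u\mapsto u+\pi$,
and $\sin3u\sin u$ has mean zero. The same holds for $v$. So $f_t$ is
defined on the torus $(\R/2\pi\Z)^2$. Its first fundamental form
$$
\sin^23u\,du^2+\tfrac12\sin3u\sin3v\sin u\sin v\,du\,dv+\sin^23v\,dv^2
$$
does not depend on $t$. A normal vector is
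$(-\tan\alpha,-\tan\beta,1)$. Since $\sin3u$ and $\cos u$ have no
common zero, $f_t$ is a front. By Lemma \ref{lem:edge}, its singular
points are cuspidal edges, except for the $36$ points where
$\sin3u=\sin3v=0$. The images of the singular circles are plane curves,
whose tangent lines sweep the angles $2\arcsin(t/2)$ and
$2\arcsin(1/2t)$. Hence the fronts $f_t$ are mutually non-congruent,
even after a change of parameters.

\appendix
\section{Convergence of the iteration}
We prove the form of the Nash--Moser theorem used in Proposition
\ref{prop:hol} (cf.\ \cite{Zeh}). The norms $\|U\|_k$ and $\|\E\|_k$
are the sums of the $H^k$ norms of the function components and of fixed
norms of the finite dimensional components. For $N\ge1$, let $S_N$
project the function components of $U$ onto the spherical harmonics of
degree at most $N$, and leave the other components unchanged. For
$k\le l$,
$$
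\|S_NV\|_l\le CN^{l-k}\|V\|_k,\qquad
\|V-S_NV\|_k\le CN^{k-l}\|V\|_l .
$$

\begin{lemma}\label{lem:NM}
Let $\E(U)$ and the linear operators $\mathcal R(U)$ depend on a
parameter $\z$, and suppose that $\|\E(0)\|\to0$ as $\z\to0$. Assume
that there are $d\ge1$ and $\delta>0$ such that the following hold for
smooth $U,V$ with $\|U\|_{2d}\le\delta$, $\|V\|_d\le\delta$, for
$|\z|\le\delta$, and for all $k\ge0$.
\begin{enumerate}
\item $\|\E(U)\|_k\le C_k(1+\|U\|_{k+d})$.
\item $\|D\E(U)V\|\le C\|V\|_d$ and
$\|\E(U+V)-\E(U)-D\E(U)V\|\le C\|V\|_d^2$.
\item For smooth $g$,
\begin{gather*}
\|\mathcal R(U)g\|_k\le C_k(\|g\|_{k+d}+\|U\|_{k+d}\|g\|_d),\\
\|D\E(U)\mathcal R(U)g-g\|\le C\|\E(U)\|_d\|g\|_d .
\end{gather*}
\end{enumerate}
Then, for a large $N_0$ and $N_{j+1}=N_j^{3/2}$, the sequence
$$
U_0=0,\qquad U_{j+1}=U_j+S_{N_j}V_j,\qquad
V_j=-\mathcal R(U_j)\E(U_j)
$$
converges in $\|\cdot\|_{2d}$, uniformly for small $\z$, and
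$\|\E(U_j)\|\to0$.
\end{lemma}
\begin{proof}
We show by induction that
$$
\|\E(U_j)\|\le N_j^{-5d},\qquad 1+\|U_j\|_{21d}\le N_j^{5d},\qquad
\|U_j\|_{2d}\le\delta .
$$
Once $N_0$ is fixed, this holds for $j=0$ if $\z$ is small. Assume it
up to $j$, and write $N=N_j$. The constants below do not depend on $j$,
$N_0$ or $\z$. By (a) we have $\|\E(U_j)\|_{20d}\le CN^{5d}$, and by
interpolation $\|\E(U_j)\|_{2d}\le CN^{-4d}$. Then (c) gives
$\|V_j\|_d\le CN^{-4d}$ and $\|V_j\|_{19d}\le CN^{5d}$. Hence
$$
\|S_NV_j\|_{2d}\le CN^{-3d},\quad
\|S_NV_j\|_{21d}\le CN^{7d},\quad
\|V_j-S_NV_j\|_d\le CN^{-13d}.
$$
By (b) and (c),
$$
\|\E(U_{j+1})\|\le C\bigl(\|\E(U_j)\|_d^2+\|V_j-S_NV_j\|_d
+\|S_NV_j\|_d^2\bigr)\le CN^{-8d}.
$$
We have $N_{j+1}^{5d}=N^{15d/2}$, and $\sum_jN_j^{-3d}$ tends to $0$ as
$N_0\to\infty$. So the three inequalities hold for $j+1$ if $N_0$ is
large. The bound for $\|S_NV_j\|_{2d}$ gives the uniform convergence.
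\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{ARS} H. Alencar, H. Rosenberg and G. Silva Neto,
{\it A spectral criterion for the local rigidity of nonconvex spheres
of revolution and Euler's rigidity problem}, arXiv:2612.38092.

\bibitem{BP} D. Bambusi and S. Paleari,
{\it Families of periodic solutions of resonant PDEs},
J. Nonlinear Sci. {\bf 11} (2001), 69--87.

\bibitem{BHS} A. I. Bobenko, T. Hoffmann and A. O. Sageman-Furnas,
{\it Compact Bonnet pairs: isometric tori with the same curvatures},
Publ. Math. Inst. Hautes \'Etudes Sci. (2025).

\bibitem{CV} S. Cohn-Vossen,
{\it Unstarre geschlossene Fl\"achen},
Math. Ann. {\bf 102} (1930), 10--29.

\bibitem{Con} R. Connelly,
{\it A counterexample to the rigidity conjecture for polyhedra},
Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 47} (1977), 333--338.

\bibitem{GQRZ} M. Ghomi, H. Qiu, M. Raffaelli and Y. Zhang,
{\it Nonrigidity of smooth tight surfaces}, arXiv:2611.17269.

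\bibitem{HH} Q. Han and J.-X. Hong,
{\it Isometric embedding of Riemannian manifolds in Euclidean spaces},
Math. Surveys Monogr. {\bf 130}, Amer. Math. Soc., 2006.

\bibitem{HNSUY} A. Honda, K. Naokawa, K. Saji, M. Umehara and
K. Yamada,
{\it Cuspidal edges with the same first fundamental forms along a
knot}, arXiv:1908.06609.

\bibitem{HNUY} A. Honda, K. Naokawa, M. Umehara and K. Yamada,
{\it Isometric deformations of wave fronts at non-degenerate singular
points}, Hiroshima Math. J. {\bf 50} (2020), 269--312.

\bibitem{Hu} Hu, {\it Smooth isometric bending of a closed sphere},
preprint (2026), hexagon:2611.00534, as cited in \cite{ARS}.

\bibitem{IP} G. Iooss and P. I. Plotnikov,
{\it Small divisor problem in the theory of three-dimensional water
gravity waves}, Mem. Amer. Math. Soc. {\bf 200} (2009).

\bibitem{Iz} I. Izmestiev,
{\it Infinitesimal rigidity of smooth convex surfaces through the
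second derivative of the Hilbert--Einstein functional},
Dissertationes Math. {\bf 492} (2013).

\bibitem{KRSUY} M. Kokubu, W. Rossman, K. Saji, M. Umehara and
K. Yamada, {\it Singularities of flat fronts in hyperbolic space},
Pacific J. Math. {\bf 221} (2005), 303--351.

\bibitem{MS} L. F. Martins and K. Saji,
{\it Geometric invariants of cuspidal edges},
Canad. J. Math. {\bf 68} (2016), 445--462.

\bibitem{MSUY} L. F. Martins, K. Saji, M. Umehara and K. Yamada,
{\it Behavior of Gaussian curvature and mean curvature near
non-degenerate singular points on wave fronts},
Springer Proc. Math. Stat. {\bf 154} (2016), 247--281.

\bibitem{McK} P. J. McKenna,
{\it On solutions of a nonlinear wave question when the ratio of the
period to the length of the interval is irrational},
Proc. Amer. Math. Soc. {\bf 93} (1985), 59--64.

\bibitem{Mor} C. B. Morrey, Jr.,
{\it On the analyticity of the solutions of analytic non-linear
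elliptic systems of partial differential equations I},
Amer. J. Math. {\bf 80} (1958), 198--218.

\bibitem{NUY} K. Naokawa, M. Umehara and K. Yamada,
{\it Isometric deformations of cuspidal edges},
Tohoku Math. J. {\bf 68} (2016), 73--90.

\bibitem{Nir} L. Nirenberg,
{\it An abstract form of the nonlinear Cauchy--Kowalewski theorem},
J. Differential Geom. {\bf 6} (1972), 561--576.

\bibitem{Olv} F. W. J. Olver,
{\it Second-order linear differential equations with two turning
points}, Philos. Trans. Roy. Soc. London Ser. A {\bf 278} (1975),
137--174.

\bibitem{SUY} K. Saji, M. Umehara and K. Yamada,
{\it The geometry of fronts}, Ann. of Math. {\bf 169} (2009), 491--529.

\bibitem{See} R. T. Seeley,
{\it Extension of $C^\infty$ functions defined in a half space},
Proc. Amer. Math. Soc. {\bf 15} (1964), 625--626.

\bibitem{Yau} S.-T. Yau, {\it Problem section},
Seminar on Differential Geometry, Ann. of Math. Stud. {\bf 102},
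Princeton Univ. Press, 1982, 669--706.

\bibitem{Zeh} E. Zehnder,
{\it Generalized implicit function theorems with applications to some
small divisor problems I},
Comm. Pure Appl. Math. {\bf 28} (1975), 91--140.
\end{thebibliography}}
\end{document}
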